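\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\gin}{\gamma_{\mathrm{in}}}
\newcommand{\gout}{\gamma_{\mathrm{out}}}

\begin{document}

\title[Reduced $L^p$-cohomology of solvable groups]
{The reduced $L^p$-cohomology of some finitely generated solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\geq 3$. We construct a finitely generated solvable group $G$ whose $k$th reduced $L^p$-cohomology space is nonzero for every $p\in(1,\infty)$ other than $2$. More precisely, for $p\leq p'$ the natural map from its reduced $L^p$-cohomology to its reduced $L^{p'}$-cohomology is nonzero in degree $k$ exactly when $2\notin[p,p']$. Any finitely generated solvable group can be prescribed as a retract of $G$.
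\end{abstract}

\maketitle

\section{Introduction}
All groups in this paper are discrete, all coefficients are real, and $1<p<\infty$. Let $G$ be a finitely generated group. The space $L^p(G)$ of $p$-summable functions on $G$ is a $G$-module under $(g\cdot u)(x)=u(xg)$. Write $C^n(G,L^p(G))$ for the space of maps $G^n\to L^p(G)$, with the topology of pointwise convergence. These spaces form a complex with differential
\begin{multline*}
(\delta f)(g_1,\ldots,g_{n+1})=g_1\cdot f(g_2,\ldots,g_{n+1})\\
+\sum_{i=1}^n(-1)^if(g_1,\ldots,g_ig_{i+1},\ldots,g_{n+1})+(-1)^{n+1}f(g_1,\ldots,g_n).
\end{multline*}
The quotient of the $n$-cocycles by the closure of the $n$-coboundaries is the reduced $L^p$-cohomology space $\overline H^n_{(p)}(G)$. For $p\leq p'$ the inclusion $L^p(G)\subseteq L^{p'}(G)$ induces a map $\overline H^n_{(p)}(G)\to\overline H^n_{(p')}(G)$.

Cheeger and Gromov \cite{CG} proved that $\overline H^n_{(2)}(G)=0$ for all $n$ when $G$ is infinite and amenable; see \cite{KPV} for this formulation. Gromov \cite[Section 8.A]{Gromov} conjectured the same for every $p$, as is recorded in \cite[Section 1.2]{Tessera}. In degree one, vanishing was shown by Puls \cite{Puls} for groups of polynomial growth, by Tessera \cite{Tessera} for groups with controlled F\o lner sequences, and by Gournay \cite{Gournay} for Liouville groups and for all amenable groups when $p\leq2$. In all degrees it is known for a large class of groups with infinite center \cite{Gromov,Kappos}.

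We show that the conjecture fails for solvable groups, at every exponent $p\neq2$. Given $k\geq3$ and any finitely generated group $A$, we construct a finitely generated split extension $G$ of $A$, with solvable kernel of derived length at most nine, such that $\overline H^k_{(p)}(G)\to\overline H^k_{(p')}(G)$ is nonzero whenever $p\leq p'$ and $2\notin[p,p']$. This is Theorem \ref{main}. Our argument does not treat degrees one and two, and it says nothing about finitely presented groups.

The cocycle lives on the boundary of an infinite tube in $G$. The $j$th stage of the tube carries a fixed linear system over a finite subgroup $H_j$. A cocycle must be defined at all scales, and this forces its coefficients to be invariant under larger and larger finite subgroups as one moves along the tube. When $p\neq2$, the linear system lets us gain this invariance at the cost of a very small error. The cycle that detects the class runs along the core of the tube.

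Several ingredients come from elsewhere. The closest earlier results are Puls's $L^p$ zero divisors \cite{PulsZero} and the obstruction to an $L^p$-dimension found by Monod and Petersen \cite{MP}. Both rest on $p$-summable functions with very small spectral support. Storing a sequence of finite groups in commutators of distant generators goes back to \cite{NN} and is used in the diagonal products of \cite{BZ}. Linear algebra is encoded in lamp configurations in \cite{DS,Austin}. We also use a bent function \cite{Rothaus}, a clock of the kind used in \cite{KSV}, and the Peierls argument from percolation theory.

\section{Preliminaries}
Give $G$ a left invariant word metric. An \emph{$n$-simplex} is a tuple $(g_0,\ldots,g_n)$, and it is \emph{$R$-small} if its diameter is at most $R$. Chains and cochains are real functions on simplices, with the usual operators $\partial$ and $\delta$ and the usual cup product. Let $\|c\|_{p,R}$ be the $p$-norm of the restriction of $c$ to the $R$-small simplices. The formula
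$$f(g_1,\ldots,g_n)(g)=c(g,gg_1,\ldots,gg_1\cdots g_n)$$
identifies $C^n(G,L^p(G))$ with the space of cochains $c$ for which all the seminorms $\|c\|_{p,R}$ are finite. It respects differentials and topologies; compare \cite{BR}.

\begin{Lem}\label{dual}
Let $p\leq p'$ and $\frac1{p'}+\frac1q=1$. Let $c\in C^k(G,L^p(G))$ be a cocycle, and let $z$ be a $q$-summable $k$-cycle supported on the $R$-small simplices for some $R$. If $\langle c,z\rangle\neq0$, then $c$ represents a nonzero class in $\overline H^k_{(p')}(G)$.
\end{Lem}
\begin{proof}
Pairing with $z$ is continuous on $C^k(G,L^{p'}(G))$ and kills the coboundaries.
\end{proof}

Functions on a group are multiplied by convolution, and they act on chains from the left. We put $u^*(g)=u(g^{-1})$. For a finite subgroup $K$ we put $e_K=|K|^{-1}\sum_{\kappa\in K}\kappa$, and $e_g=e_{\langle g\rangle}$. A prime on a group denotes its commutator subgroup.

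\begin{Lem}\label{product}
Let $E$ be a subgroup of $G$ with $E\cap gEg^{-1}=1$. Then $\|ugv\|_p=\|u\|_p\|v\|_p$ for all $u,v\in\R E$.
\end{Lem}
\begin{proof}
The map $(h,h')\mapsto hgh'$ is injective on $E\times E$.
\end{proof}

Let $T_1=1009$, and let $T_{j+1}$ be the least prime that is at least $2^{\sqrt{T_j}}$. Then
\begin{equation}\label{growth}
T_{j-1}\leq(\log_2T_j)^2,\qquad T_j^2\leq T_{j+1}\leq2^{\sqrt{T_j}+1},\qquad T_{j+2}\geq2^{T_j}.
\end{equation}
We call a sequence $(t_j)$ \emph{tame} if, for some $l$, we have $t_j\leq T_{\lfloor j/2\rfloor+l}$ for all large $j$. The sequence $t_j=j$ is tame. Tameness is preserved by sums, products, partial sums, shifts of the index, and $t\mapsto2^t$. A tame sequence is eventually smaller than $T_{j-2}$.

\section{Two linear systems over finite groups}\label{systems}
This section supplies the finite groups $\Gamma_j$ and two linear systems. The first system will serve for exponents above $2$ and the second for exponents below $2$.

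Fix $j$ and write $T=T_j$. Take the Heisenberg group over $\Z/T$, with generators $\mathsf x,\mathsf y$ and central commutator $\mathsf z$. Extend it by the two commuting involutions that invert one generator and fix the other. The extension acts on $\Z/T$: the element $\mathsf x$ adds $1$, the involution inverting $\mathsf x$ changes sign, and $\mathsf y$ and the other involution act trivially. Let $\Delta$ be the permutational wreath product for this action, with the product of two dihedral groups of order eight at each point of $\Z/T$. Let $\mathsf a,\mathsf b$ be the central involutions of the two dihedral groups at $0$, and put $E=\langle\mathsf x,\mathsf y,\mathsf a,\mathsf b\rangle$. Each of these four generators is a commutator of two involutions of $\Delta$.

Let $\Theta$ be dihedral of order $2T_{j+1}$, and put $\Delta^-=\Z/2\wr(\Delta\times\Theta)$. In a wreath product $\Z/2\wr X$ we write $\lambda_0$ for the base element supported at the identity of $X$, and we call the component of an element in $\bigoplus_X\Z/2$ its \emph{base part}. Let $\mathsf c\in\Delta^-$ be the conjugate by $\lambda_0$ of a rotation of order $T_{j+1}$. It is also a commutator of two involutions. Put $C=\langle\mathsf c\rangle$.

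The group $\Delta\times\Delta^-$ contains one copy $E^+$ of $E$ in the first factor and another copy $E^-$ in $\Delta\leq\Delta^-$. Let $\Gamma_j$ be the subgroup generated by the $18$ involutions used to write the generators of $E^+$, $E^-$ and $C$ as commutators. It has derived length at most six, and $|\Gamma_j|\leq T_{j+l}$ for some fixed $l$. The projections of $\Delta^-$ onto $\Theta$ and onto $\Delta$ give homomorphisms
$$\alpha\colon\Gamma_j\to\Delta\times\Theta,\qquad\beta\colon\Gamma_j\to\Delta\times\Delta,$$
both equal to the identity on the first factor.

\begin{Lem}\label{finite}
Both $\alpha$ and $\beta$ are injective on $E^+$. The map $\alpha$ is injective on $C$ and trivial on $E^-$, while $\beta$ is injective on $E^-$ and trivial on $C$. If $1\neq c\in C$, then $E^-\cap cE^-c^{-1}=1$.
\end{Lem}
\begin{proof}
Only the last statement needs proof. The base part of $c$ is supported on two points of $1\times\Theta$. If $hc=ch'$ with $h,h'\in E^-$, then this support is invariant under $h\in\Delta$. Hence $h=1$.
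\end{proof}

In $\R E$ put $U=\mathsf x(1+\mathsf a+\mathsf b-\mathsf{ab})$ and $P=e_{\mathsf y}(1-e_{\mathsf z})$. Since $\|U\|_1=4$, we may define
$$f=e_{\mathsf y}U(8-U)^{-1}P,\qquad w=P/P(1).$$
Note that $w(1)=1$, $wP=w$ and $\|w\|_1\leq4T$.

\begin{Lem}\label{clock}
We have $f^*=f$, and there is $\phi=\phi^*=\phi P\in\R E$ with $\phi f=f\phi=P$. Moreover
$$\|f\|_1\leq8\cdot2^{-T},\qquad\|\phi\|_1\leq4\cdot8^T,\qquad\|f\|_r\|\phi\|_r\leq32\cdot4^{(2/r-1)T}\quad(1\leq r<\infty).$$
\end{Lem}
\begin{proof}
The elements $\mathsf y$ and $\mathsf z$ commute with the conjugates $\mathsf a_i,\mathsf b_i$ of $\mathsf a,\mathsf b$ by $\mathsf x^i$. If $T$ does not divide $l$, then $\mathsf y$ and $\mathsf x^{-l}\mathsf y\mathsf x^l$ generate $\langle\mathsf y,\mathsf z\rangle$. So $e_{\mathsf y}\mathsf x^lP=0$, and hence $e_{\mathsf y}U^lP=0$. Also $U^T=2^Tu$, where
$$u=\prod_{i\in\Z/T}\tfrac12(1+\mathsf a_i+\mathsf b_i-\mathsf a_i\mathsf b_i).$$
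This element commutes with $P$ and satisfies $u^*=u$ and $u^2=1$. It has absolute value $2^{-T}$ on $4^T$ points, so $\|u\|_r=2^{(2/r-1)T}$. With $\epsilon=4^{-T}$ we obtain
$$f=\sum_{l\geq1}(\epsilon u)^lP=\frac{\epsilon u+\epsilon^2}{1-\epsilon^2}P.$$
Put $\phi=(\epsilon^{-1}u-1)P$. The identities are now clear. Since $\|P\|_1\leq2$ and $\epsilon\leq\|u\|_r$, we have $\|f\|_r\leq8\epsilon\|u\|_r$ and $\|\phi\|_r\leq4\epsilon^{-1}\|u\|_r$.
\end{proof}

Let $F$ be the free product of $18$ groups $\langle s_a\rangle$ of order two, mapped onto $\Gamma_j$ by the chosen involutions. The generators of $E^\pm$ and $C$, and the elements $\mathsf z$, are images of words in $F'$ that do not depend on $j$. We denote these words by the same letters.

A \emph{linear system} is a finite set of elements $\rho$, called relations, of a free left $\Z F'$-module whose finitely many basis elements are called unknowns. The notation $\gamma=\av_g(\zeta)$ stands for the two relations $(1-g)\gamma=0$ and $\zeta-\gamma=(1-g)\gamma'$, where $\gamma'$ is a new unknown. Both of our systems contain the relations
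$$\gamma_1=\av_{\mathsf z}(\gamma_0),\quad\gamma_2=\av_{\mathsf y}(\gamma_0-\gamma_1),\quad(8-U)\gamma_3=\gamma_2,\quad\gamma_4=\av_{\mathsf y}(U\gamma_3).$$
The system $(+)$ uses the letters of $E^+$ and has the further relations $\gin=\gamma_4$ and $\gout=\gamma_0$. The system $(-)$ uses the letters of $E^-$ and has the further relations
$$\gamma_2=\gamma_0,\quad\gamma_5=\av_{\mathsf z}(\gin),\quad\gamma_4=\av_{\mathsf y}(\gin-\gamma_5),\quad\gout=\gamma_0+(1-\mathsf c)\gamma_6.$$
Let $\mathcal M_j^\pm$ be the left $\R\Gamma_j'$-module presented by the system $(\pm)$.

\begin{Lem}\label{solve}
\begin{enumerate}
\item[(a)] In $(+)$ the element $\gin-f\gout$ is a combination of the relations with coefficients in $\R\Gamma_j'$ of $1$-norm $O(T)$. In $(-)$ the same holds for $P\gin-f\gamma_0$ and $P\gamma_0-\gamma_0$.
\item[(b)] There is a module homomorphism $\varphi\colon\mathcal M_j^+\to\R\Gamma_j'$ with $\varphi(\gin)=f$ and $\varphi(\gout)=1$.
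\item[(c)] For each $c\in C$ there is a module homomorphism $\varphi_c\colon\mathcal M_j^-\to\R\Gamma_j'$ with $\varphi_c(\gin)=1$ and $\varphi_c(\gout)=c\phi$.
\end{enumerate}
\end{Lem}
\begin{proof}
If $g$ has order $T$, then $1-e_g=\zeta_g(1-g)$ with $\|\zeta_g\|_1\leq T$. Therefore the pair $\gamma=\av_g(\zeta)$ implies $\gamma=e_g\zeta$, with coefficients of norm at most $T$. Conversely the pair can be solved for any value of $\zeta$. So the common relations imply $\gamma_2=P\gamma_0$ and $\gamma_4=f\gamma_0$, and they can be solved for any value of $\gamma_0$. The other factors used in this deduction have bounded $1$-norm. This gives (a) and (b). For (c) take $\gamma_0=\phi$, and use $P\phi=\phi$, $f\phi=P$ and $c-1\in(1-\mathsf c)\R C$.
\end{proof}

\section{A polyhedron that carries the systems}\label{poly}
From now on $k\geq3$ is fixed, $m=k-2$ and $L=100$. We realize the two systems in a polyhedron whose dilates by powers of $L$ fit together end to end.

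Take an oriented $m$-sphere for each unknown of each system. Write each relation as a sum of terms $\pm g\gamma$ with $g\in F'$. For this relation take an $(m+1)$-sphere with one hole for each term, and glue the boundary of the hole to $\gamma$ by a PL homeomorphism of degree $\pm1$. If $g=s_{a_1}\cdots s_{a_l}$, mark $l$ disjoint spheres parallel to the hole. Label them $a_1,\ldots,a_l$ in the order in which they are met on the way to the hole, and call them \emph{doors}. Finally attach one end of a cylinder $S^m\times[0,1]$ to each of the four spheres $\gin,\gout$. Denote the free ends by $\gin^\circ,\gout^\circ$. The result is a polyhedron $Y=Y^+\sqcup Y^-$. The pieces into which the doors cut $Y$ are called \emph{rooms}.

Each room has a \emph{parity} in $F/F'$. It is trivial for the rooms that contain unknowns, and it changes by $s_a$ across a door labelled $a$. Take one copy of each room for each $\sigma\in F$ of its parity, and glue the copy $\sigma$ to the copy $\sigma s_a$ across a door labelled $a$. We obtain a covering $\widetilde Y$ on which $F'$ acts from the left, and an equivariant function $\sigma\colon\widetilde Y\to F$. On a door we use the value from one chosen side. We lift the unknowns and the cylinders to the sheet $\sigma=1$. By construction, the lifted sphere with holes that belongs to $\rho$ is a chain $y_\rho$ with $\partial y_\rho=\rho$. The cylinders are chains $\nu_{\rm in},\nu_{\rm out}$ with boundaries $\gin^\circ-\gin$ and $\gout^\circ-\gout$.

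Put $Z=Y\times[0,1]$, with doors and rooms thickened accordingly. The part of $Z$ over the outer half of a cylinder is a \emph{neck}. Identify the necks piecewise linearly with the sets
$$\{t(e_0+u)\}\subset\R e_0\oplus\R^{m+1},$$
where $1\leq t\leq5$ for an input and $20\leq t\leq100$ for an output, and where $1\leq|u|_\infty\leq2$ for $Y^+$ and $3\leq|u|_\infty\leq4$ for $Y^-$. The free ends are at $t=1$ and $t=100$, and $Y\times\{0\}$ corresponds to the smaller value of $|u|_\infty$. Let $\vartheta$ be the closed $m$-form obtained by pulling back the normalized volume form of $S^m$ under $u\mapsto u/|u|$. We choose the identifications so that $\vartheta$ has integral $1$ over the cross sections of the necks.

Triangulate $Z$ so that all the pieces named above are subcomplexes. We require that the necks be triangulated linearly, that they form a full subcomplex, and that no simplex meet two of them. We also require that multiplication by $L$ carry the triangulation at $t=1$ to the one at $t=100$, and we order the vertices compatibly with this map.

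Add new coordinate vectors $e_*,e_1',\ldots,e_{18}'$, and a vector $e_v$ for each vertex $v$ outside the necks. Send such a vertex to $10e_0+e_a'+e_v$ if it lies in a door labelled $a$, and to $10e_0+e_v$ otherwise. Extending linearly embeds $Z$ in a space $\R^d$. Indeed, the coordinates $e_v$ determine the barycentric coordinates outside the necks, and what remains is a known multiple of a point of a neck.

The coordinate along $e_0$ is the \emph{height}, written $\hgt$. Points outside the necks have heights between $5$ and $20$. Let $V=\Z^d$, and let $V_a$ be spanned by those $e_v$ for which $v$ lies in a door labelled $a$. The $V_a$ are independent, and the doors labelled $a$ lie in $10e_0+e_a'+\R V_a$. The dilates $L^jZ$ meet only along the ends of their necks. Let $Z^\sharp$ be $Z$ with its output necks prolonged to height $500$.

We also need room for fillings. In $Y=Y\times\{0\}$ cone off each door and each free end, and then cone off each enlarged room. Call the result $\widehat Y$. Map it linearly to $\R^d$ by sending the three kinds of apex to $10e_0+e_a'$, $te_0$ and $10e_0$. The covering and the function $\sigma$ extend to $\widehat Y$, $Z$ and $Z^\sharp$.

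\begin{Lem}\label{fill}
Every $(m+1)$-cycle in the covering of $\widehat Y$ bounds, and so does each lifted sphere $\gamma$.
\end{Lem}
\begin{proof}
The covering consists of contractible rooms glued along disjoint contractible doors, so it has the homotopy type of a graph. Each $\gamma$ lies in a single room.
\end{proof}

Let $\mathcal O$ be an open regular neighborhood of $Z^\sharp$ in $\R^d$, with its covering $\widetilde{\mathcal O}$.

\begin{Lem}\label{forms}
Fix a sign. For each $j$ there is a closed $F'$-equivariant $m$-form $\xi_j$ on $\widetilde{\mathcal O}$, with values in $\mathcal M_j^\pm$, that vanishes over the part of the opposite sign and has the following property. On the sheet $\sigma=1$ it equals $\vartheta\gin$ near the slice of the input neck at height $2$, and $\vartheta\gout$ near the slice of the output neck at height $200$. The neighborhoods of the slices do not depend on $j$.
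\end{Lem}
\begin{proof}
Consider the finite covering of $Y^\pm$ with group $\Gamma_j'$. Its $(m+1)$st homology relative to the lifted unknowns is spanned by the translates of the $y_\rho$. By the exact sequence of the pair, $\mathcal M_j^\pm$ embeds in its $m$th real homology. By Maschke's theorem there is an equivariant retraction onto $\mathcal M_j^\pm$. By de Rham's theorem and averaging, this retraction is given by integrating a closed equivariant form. A small neighborhood of either slice has the homotopy type of $S^m$, so there the form differs from the required one by an exact form. Subtract equivariantly the differential of a primitive multiplied by a cutoff function.
\end{proof}

\section{A description of $G$}\label{group}
Let $A$ be a finitely generated group and put $B=V\times A$, with height taken from $V$. We build $G$ over $B$ in three steps, and then determine which elements commute with the subgroups $H_j$.

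A \emph{switch} is a pair $(a,xV_a)$ with $1\leq a\leq18$ and $x\in B$. It has a well defined height, and we say that it passes through the points of $xV_a$. Let $\mathcal F$ be the free product of groups of order two indexed by the switches, and let $\Omega$ be its abelianization. The group $B$ acts on both. For $j\geq1$ put
$$s_{j,a}=\bigl(a,\,L^j(10e_0+e_a')V_a\bigr),\qquad I_j=[3L^j,3L^{j+1}).$$
The switch $s_{j,a}$ passes through the doors labelled $a$ of $L^jZ$. If $a\neq b$, then the pair $(ns_{j,a},ns_{j,b})$ determines $j$ and $n\in B$. For the $e_a'$-coordinates of the two switches differ by $L^j$, and $V_a\cap V_b$ is trivial.

The first step stores the groups $\Gamma_j$. Let $\pi_j\colon\mathcal F\to\Gamma_j$ send $s_{j,a}$ to the $a$th chosen involution and kill all other switches. Let $\Omega_j\leq\Omega$ be spanned by the switches of height at least $2L^{j+1}$. Define
$$\varpi_j\colon\mathcal F\to\alpha(\Gamma_j)\wr\Omega_j$$
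by sending $s_{j,a}$ to $\alpha\pi_j(s_{j,a})$ in the coordinate $0$, sending the switches in $\Omega_j$ to themselves, and killing the rest. Put $r_j=(\pi_j,\varpi_j)$, with image $W_j$. An extra subscript $n\in B$ denotes a translate, as in $\pi_{j,n}(g)=\pi_j(n^{-1}gn)$.

The second step makes each $r_i$ sensitive to what lies below it. We say that $i$ \emph{views} the pair $(j,n)$ if $j\geq i-1$ and $10L^i-\hgt n\in I_{j+1}$. Let $u_i\colon\mathcal F\to U_i$ be the product, over the pairs viewed, of the maps $\alpha\pi_{j,n}$ for $j\geq i$ and $\beta\pi_{j,n}$ for $j=i-1$. A switch not killed by the coordinate $(j,n)$ has height at most $10L^i-290L^j$. Define $\hat r_i\colon\mathcal F\to\Z/2\wr(W_i\times U_i)$ on switches by
$$\hat r_i(s)=\lambda_0r_i(s)\lambda_0\quad\text{if }\hgt s\geq10L^i,\qquad\hat r_i(s)=u_i(s)\quad\text{otherwise}.$$
We call the translate $\hat r_{i,n}$ the \emph{record} $(i,n)$. It has \emph{level} $i$ and \emph{height} $\hgt n+10L^i$. It views $(j,1)$ exactly when $i\leq j+1$ and its height lies in $I_{j+1}$.

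Let $\Lambda$ be the image of $\mathcal F$ in the product of $\Omega$ and all the records. Put $Q=\Lambda\rtimes B$ and $\overline Q=\Omega\rtimes B$. The kernel of $Q\to\overline Q$ is $\Lambda'$. Both groups are generated by $B$ and the $18$ switches through $1$, and we use the resulting word metrics. Let $\Lambda(x,t)$ be generated by the switches that pass within distance $t$ of $x\in B$. Let $H_j\leq\Lambda$ be the image of $F'$ under $s_a\mapsto s_{j,a}$.

\begin{Lem}\label{records}
\begin{enumerate}
\item[(a)] If $\hat r_{i,n}(g)$ has zero base part, then $r_{i,n}(g)=1$.
\item[(b)] We have $r_{i,n}(H_j)=1$ unless $(i,n)=(j,1)$, and $\pi_j$ maps $H_j$ isomorphically onto $\Gamma_j'$. Apart from $(j,1)$, an element of $H_j$ can be nontrivial only in records that view $(j,1)$. There it is an element of $U_i$ supported in the coordinate $(j,1)$.
\item[(c)] If $\Lambda(x,t)'$ is nontrivial in a record of level $i$, then $L^{i-1}\leq2t$ and the height of the record is within $10^5t$ of $\hgt x$.
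\end{enumerate}
\end{Lem}
\begin{proof}
(a) Summing base parts over $U_i$ gives a homomorphism to $\Z/2\wr W_i$. It takes $\hat r_{i,n}(g)$ to $\lambda_0r_{i,n}(g)\lambda_0$, whose base part is nonzero unless $r_{i,n}(g)=1$.

(b) The switches $s_{j,a}$ have a common height. If $(i,n)\neq(j,1)$, then at most one of them has the form $ns_{i,a}$, so their images under $r_{i,n}$ commute. Because of the common height, each record maps them all by the first rule or all by the second. On $H_j$ the map $\varpi_j$ is $\alpha\pi_j$ in the coordinate $0$. The claims follow.

(c) Some two switches passing within $t$ of $x$ fail to commute in the record $(i,n)$. Suppose both are mapped by the first rule. Then one is $ns_{i,a}$, and the other is either $ns_{i,b}$ with $b\neq a$ or is higher by at least $190L^i$. Hence $L^i\leq2t$, and the height of the record is that of $ns_{i,a}$. If both are mapped by the second rule, they fail to commute in some viewed coordinate $(j,n')$. Then $L^j\leq2t$, and the record is less than $3L^{j+2}$ above them. In the mixed case the height of the record lies between their heights, and these differ by at least $290L^j$ for some $j\geq i-1$.
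\end{proof}

We identify $H_j$ with $\Gamma_j'$, and write $E_j^\pm,C_j,f_j,\phi_j,w_j,P_j$ for the objects of Section \ref{systems} inside $H_j$ and $\R H_j$. Let $\sigma_j(y)\in\Lambda$ be the image of $\sigma(y)$ under $s_a\mapsto s_{j,a}$. For $y$ in the covering of $Z^\sharp$ or of $\widehat Y$, put
$$\iota_j(y)=\sigma_j(y)\lfloor L^jy\rfloor\in Q.$$
Here $\lfloor L^jy\rfloor\in V$ is obtained by projecting $y$ to $\R^d$, dilating, and rounding each coordinate down. Let $\overline Z_j$ be the image of $\iota_j(\widetilde Z)$ in $\overline Q$, and let $\overline Z=\bigcup_j\overline Z_j$.

Fix a large integer $J$, depending only on $Z$. For $j\geq J$ define the \emph{tube} and the \emph{shell} by
$$\mathcal T_j=\{\bar g\in\overline Q:\hgt\bar g\in I_j,\ d(\bar g,\overline Z)\leq5j\},\qquad\Sigma_j=\{\bar g\in\mathcal T_j:d(\bar g,\overline Z)>j\}.$$
Their cardinalities are tame. Let $\mathcal T$ and $\Sigma$ be their unions over $j$. An \emph{ordered product of stage $j$} is a product $s_{j,a_1}\cdots s_{j,a_l}$ with $a_1<\cdots<a_l$, possibly empty. For each $\bar g\in\mathcal T_j$ choose a lift
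$$s(\bar g)=\iota_i(y)\,g_1\in Q,$$
where $y\in\widetilde Z$, the element $\sigma_i(y)$ is an ordered product, and $g_1$ has length at most $5j$.

The third step adds the lamps. For $\lambda\in\Lambda'$ let $\epsilon_j(\lambda)$ be the coordinate of $\varpi_j(\lambda)$ at $0\in\Omega_j$. This defines a homomorphism on $\Lambda'$. Put
$$S=\{\lambda\in\Lambda':\epsilon_j(g\lambda g^{-1})=1\text{ whenever }j\geq J,\ g\in Q,\ \bar g\in\Sigma_{j+1}\}.$$
Let $M=\bigoplus_{Q/S}\Z/2$ and
$$G=M\rtimes Q.$$
The basis elements $gS$ of $M$ are the \emph{lamps}, and $gS$ lies \emph{over} $\bar g$. We generate $G$ by the generators of $Q$ and the lamp $S$. Let $N=M\rtimes\Lambda'$ be the kernel of $G\to\overline Q$. The groups $W_i$ and $U_i$ have derived length at most six. So the kernel $M\rtimes(\Lambda\rtimes V)$ of the retraction $G\to A$ has derived length at most nine.

\begin{Lem}\label{lamps}
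Let $j\geq J$, $h\in H_j$ and $g\in Q$. Then $h$ fixes $gS$ if $\alpha(h)=1$, or if $\hgt g\notin I_{j+1}$, or if $\bar g\in\mathcal T_{j+1}\setminus\Sigma_{j+1}$.
\end{Lem}
\begin{proof}
Suppose $h$ moves $gS$. Then $\epsilon_i(g'g^{-1}hgg'^{-1})\neq1$ for some $g'$ over some $\Sigma_{i+1}$. Write $g'g^{-1}=\lambda n$ with $\lambda\in\Lambda$ and $n\in B$. By Lemma \ref{records}(b) we have $i=j$, $n=1$ and $\alpha(h)\neq1$. The element $\varpi_j(\lambda h\lambda^{-1})$ is supported at the image of $\lambda$ in $\Omega_j$, so this image is $0$. Thus $\bar g$ and $\bar g'$ have the same $B$-coordinate and involve the same switches of height at least $2L^{j+1}$. A point of $\mathcal T_{j+1}$ involves no lower switches. Hence $\bar g\in\mathcal T_{j+1}$ implies $\bar g=\bar g'\in\Sigma_{j+1}$.
\end{proof}

We now define the finite subgroups under which the cocycle will be invariant. For $j\geq J$, the \emph{generators of stage $j$} are the elements of the groups $\sigma\Lambda(x,j^2)'\sigma^{-1}$. Here $\sigma$ is an ordered product of stage $j$, and $x\in B$ lies within $j^2$ of $\lfloor L^jZ^\sharp\rfloor$ and satisfies $L^j\leq\hgt x\leq\frac52L^{j+1}$. Let $K$ be the group generated by the generators of all stages. Since $J$ is large, Lemma \ref{records}(c) shows the following.
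\begin{equation}\label{support}
\parbox{0.85\textwidth}{A generator of stage $j$ is trivial in every record whose level exceeds $j/2$ or whose height lies outside $[\frac12L^j,3L^{j+1})$.}
\end{equation}
In particular, for $j\geq J$,
\begin{equation}\label{trivial}
\parbox{0.85\textwidth}{$K$ is trivial in every record of level at least $j$ and height below $3L^{j+2}$.}
\end{equation}
Let $K_j$ consist of the elements of $K$ that have zero base part in all records of height at least $3L^{j+1}$. It is a subgroup, and it contains the generators of stage at most $j$. Let $M_j$ be spanned by the lamps $\kappa s(\bar g)S$ with $\kappa\in K$ and $\bar g\in\Sigma_J\cup\cdots\cup\Sigma_j$. Put $N_j=M_j\rtimes K_j$. These groups increase with $j$.

\begin{prop}\label{commute}
Let $j\geq J$.
\begin{enumerate}
\item[(a)] The orders $|N_j|$ are finite and tame, and $N_j\cap H_j=1$.
\item[(b)] The group $H_j$ centralizes $N_j$. Its subgroup $\ker\alpha$ centralizes $N_{j+1}$, and its subgroup $\ker\beta$ centralizes $H_i$ for all $i>j$.
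\item[(c)] Let $g\in N_{j+1}$, $h'\in H_{j+1}$ and $h\in H_j\cap(gh')H_j(gh')^{-1}$. If $h'\neq1$, then $\beta(h)=1$. If $g\notin N_j$, then $\alpha(h)=1$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Let $\mathrm{pr}$ be the product of the records of height below $3L^{j+1}$. By \eqref{support}, the group $\mathrm{pr}(K)$ is generated by the images of the generators of stage at most $j+1$. The group $\Lambda(x,j^2)$ is generated by a tame number of involutions, so its commutator subgroup has a tame number of generators by Schreier's formula. Hence so does $\mathrm{pr}(K)$. The maps $r_{i,n}$ with $i>(j+1)/2$ kill these generators. So the exponent of $\mathrm{pr}(K)$ divides $4\prod_{i\leq(j+1)/2}|\Gamma_i|$, which is tame. Applying Schreier's formula along the derived series, which has bounded length, shows that $|\mathrm{pr}(K)|$ is tame.

If $\kappa\in K_j$ and $\mathrm{pr}(\kappa)=1$, then all base parts of $\kappa$ vanish. By Lemma \ref{records}(a) all $r_{i,n}(\kappa)$ are trivial, and so $\kappa=1$. Thus $|K_j|$ is tame.

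Next let $\mathrm{pr}(\kappa)=1$ and $\hgt\bar g<3L^{j+1}$. The condition for $\kappa$ to fix $s(\bar g)S$ involves only maps $\varpi_{i,n}$ with $\hgt\bar g-\hgt n\in I_{i+1}$. The record $(i,n)$ is then lower than $\bar g$, so the condition holds. Hence $M_j$ is spanned by a tame number of lamps. Finally $\pi_j(K)=1$ by \eqref{trivial}, which gives $N_j\cap H_j=1$.

(b) The statements about lamps follow from Lemma \ref{lamps}. For the rest we check each record in which $h\in H_j$ can be nontrivial. In the record $(j,1)$ the group $K$ is trivial. In a record viewing $(j,1)$, an element of $K_j$ has zero base part and trivial coordinate $(j,1)$. So $h$ centralizes $K_j$.

If $\alpha(h)=1$, then $h$ is nontrivial only in records of level $j$ or $j+1$ and height below $3L^{j+2}$, where $K$ is trivial. If $\beta(h)=1$, then $h$ is nontrivial only in records of level at most $j$ and height below $3L^{j+2}$, where $H_i$ is trivial for $i>j$.

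(c) Write $g=\mu\kappa$ with $\mu\in M_{j+1}$ and $\kappa\in K_{j+1}$. Since $\pi_j(\kappa h')=1$, the hypothesis says that $h$ commutes with $\kappa h'$ and with $\mu$.

Consider a record that views $(j,1)$. Generators of stage at most $j$ are trivial in it. Generators of later stages, and $h'$, are words that do not contain the switches $s_{j,a}$. Hence the base part of $\kappa h'$ is supported on points whose coordinate $(j,1)$ is trivial. This base part is invariant under $h$. So if it is nonzero, then $h$ is trivial in that coordinate.

If $h'\neq1$, apply this to the record $(j+1,1)$. There $\kappa$ is trivial and $h'$ has nonzero base part, so $\beta(h)=1$. If $\kappa\notin K_j$, then $\kappa$ has nonzero base part in a record with height in $I_{j+1}$. Its level is less than $j$ by \eqref{trivial}, so $h'$ is trivial in it, and $\alpha(h)=1$.

If $\mu\notin M_j$, then $\mu$ involves a lamp $\kappa_1s(\bar g_1)S$ with $\bar g_1\in\Sigma_{j+1}$. The element $h$ carries it to another lamp of $\mu$ over $\bar g_1$, say $\kappa_2s(\bar g_1)S$. By the definition of $S$ we get $\alpha(h)=\epsilon_j(\kappa_2^{-1}h\kappa_1)=1$.
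\end{proof}

\section{Some approximation results}\label{approx}
Fix $1<p\leq p'<\infty$ with $2\notin[p,p']$, and let $\frac1{p'}+\frac1q=1$. If $p>2$ we use the sign $+$ throughout. Otherwise $q>2$, and we use the sign $-$. The sign is now dropped from the notation. In this section we choose the coefficients of the cocycle and of the cycle. All statements from here on are made for a sufficiently large integer $j_0$. The tame sequences that occur do not depend on $j_0$.

Put $v_{j_0-1}=\sum_{\kappa\in N_{j_0}}\kappa w_{j_0}$ in case $+$, and $v_{j_0-1}=\sum_{\kappa\in N_{j_0}}\kappa$ in case $-$.

\begin{Lem}\label{cside}
For $j\geq j_0$ there are linear maps $\Xi_j\colon\mathcal M_j\to\R N$ such that
$$\Xi_j(h\zeta)=\Xi_j(\zeta)h^{-1},\qquad\Xi_j(\zeta)\kappa=\Xi_j(\zeta)\qquad(h\in H_j,\ \kappa\in N_j),$$
and such that, with $v_j=\Xi_j(\gout)$, we have $\|\Xi_j(\gin)-v_{j-1}\|_p\leq T_j^{-5}$.
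\end{Lem}
\begin{proof}
We maintain three properties by induction: $v_{j-1}$ is right $N_j$-invariant, $\|v_{j-1}\|_1\leq16^{T_{j-1}}$, and in case $+$ also $v_{j-1}P_j=v_{j-1}$. Put $\Pi=|N_j|^{-1}\sum_{\kappa\in N_{j+1}}\kappa$.

In case $+$ put
$$v_j=v_{j-1}\phi_j\Pi w_{j+1},\qquad\Xi_j(\zeta)=v_j\varphi(\zeta)^*.$$
The invariance properties follow from Proposition \ref{commute}(b), and the bound on $\|v_j\|_1$ from Lemma \ref{clock} and \eqref{growth}. Write $\Pi w_{j+1}=e_{N_j}+\Pi'$. Every $g$ in the support of $\Pi'$ satisfies $E_j\cap gE_jg^{-1}=1$, by Proposition \ref{commute}(c) and Lemma \ref{finite}. Since $v_{j-1}\phi_je_{N_j}f_j=v_{j-1}$, Lemmas \ref{product} and \ref{clock} give
$$\|v_jf_j-v_{j-1}\|_p=\|v_{j-1}\phi_j\Pi'f_j\|_p\leq16^{T_{j-1}}\cdot4T_{j+1}|N_{j+1}|\cdot32\cdot4^{(2/p-1)T_j}.$$
As $p>2$, this is at most $T_j^{-5}$ by \eqref{growth}.

In case $-$ put
$$\Xi_j(\zeta)=|C_j|^{-1}\sum_{c\in C_j}v_{j-1}\,c^{-1}\Pi c\,\varphi_c(\zeta)^*.$$
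The element $c\phi_jc^{-1}$ is supported in $\ker\alpha$, so it commutes with $\Pi$. Hence $v_j=v_{j-1}\phi_je_{C_j}\Pi$, which has the required properties. For $g\in N_{j+1}\setminus N_j$, the conjugates $c^{-1}gc$ with $c\in C_j$ are distinct, by Proposition \ref{commute}(c) and Lemma \ref{finite}. Therefore
$$\|\Xi_j(\gin)-v_{j-1}\|_p\leq16^{T_{j-1}}|N_{j+1}|\,T_{j+1}^{1/p-1}\leq T_j^{-5}.\qedhere$$
\end{proof}

Let $\mathbf H\leq\Lambda'$ be the group generated by all $H_j$ with $j\geq j_0$.

\begin{Lem}\label{zside}
For $j\geq j_0-1$ there are $a_j\in L^q(\mathbf H)$ with the following properties.
\begin{enumerate}
\item[(a)] $\|a_{j_0-1}\|_q\leq5T_{j_0}$, and $\|a_j\|_q\leq T_{j+1}^{-5}$ for $j\geq j_0$.
\item[(b)] $\langle v_{j_0-1},a_{j_0-1}\rangle\geq\frac12$.
\item[(c)] For $j\geq j_0$ we have $a_{j-1}\gin-a_j\gout=\sum_\rho b_{j,\rho}\,\rho$, where $F'$ acts through $H_j$, the $b_{j,\rho}$ lie in $L^q(\mathbf H)$, and $\|b_{j,\rho}\|_q=O\bigl(T_j(\|a_{j-1}\|_q+\|a_j\|_q)\bigr)$.
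\end{enumerate}
\end{Lem}
\begin{proof}
In case $+$ take $a_{j_0-1}=1$ and $a_j=a_{j-1}f_j$, and apply Lemmas \ref{clock} and \ref{solve}(a).

In case $-$ put $\Pi_j=\sum_{c\in C_j}c\,w_{j+1}$, and define
$$a^\circ_{j_0-1}=w_{j_0},\qquad a^\circ_j=a^\circ_{j-1}f_j\Pi_j,\qquad d_j=a^\circ_j\phi_j-a^\circ_{j-1}.$$
Then $\|a_j^\circ\|_1\leq2^{-T_j/2}$ for $j\geq j_0$. Since $a^\circ_{j-1}P_j=a^\circ_{j-1}$, we have $d_j=a^\circ_{j-1}f_j(\Pi_j-1)\phi_j$.

Let $g=ch'$ lie in the support of $\Pi_j-1$, so that $g\neq1$. We claim that $E_j\cap gE_jg^{-1}=1$. If $c\neq1$, apply $\pi_j$ and Lemma \ref{finite}. If $c=1$, apply Proposition \ref{commute}(c) and Lemma \ref{finite}. It follows from Lemma \ref{product} that
$$\|d_j\|_q\leq4T_j\cdot4T_{j+1}^2\cdot32\cdot4^{(2/q-1)T_j}.$$
Now put
$$a_j=a^\circ_j+d_{j+1}+d_{j+2}\phi_{j+1}+d_{j+3}\phi_{j+2}\phi_{j+1}+\cdots.$$
As $q>2$, the series converges and $\|a_j-a_j^\circ\|_q\leq2^{(2/q-1)T_{j+1}}$. This gives (a). It also gives (b), because $\langle v_{j_0-1},w_{j_0}\rangle=1$ and $|N_{j_0}|$ is tame.

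By construction $a_j\phi_j=a_{j-1}$. Each term of $a_j$ is $a_j^\circ$ times a function supported in $\langle H_i:i>j\rangle$. The group $C_j$ centralizes this subgroup by Proposition \ref{commute}(b), so $a_j\mathsf c=a_j$ for the generator $\mathsf c$ of $C_j$. Hence $a_{j-1}\gin-a_j\gout$ equals
$$a_{j-1}(P_j\gin-f_j\gamma_0)+a_j(P_j\gamma_0-\gamma_0)+a_j(\gamma_0+(1-\mathsf c)\gamma_6-\gout),$$
and (c) follows from Lemma \ref{solve}(a).
\end{proof}

\section{Solvable groups and $L^p$-cohomology}
It remains to assemble the cocycle and the cycle and to pair them. We keep the notation of Section \ref{approx}, and we replace $\vartheta$ by $0$ near the necks of the opposite sign.

We first transfer chains from the polyhedra to $Q$. Iterated barycentric subdivision gives a chain map that replaces an affine simplex in $\R^d$ by a chain of affine simplices inside it, each of diameter at most one. One may use the map $\rho$ in the proof of \cite[Proposition 2.21]{Hatcher}, which depends only on the given affine simplex. Apply it, at scale $L^j$, to the simplices of the coverings of $Z$ and $\widehat Y$, and then apply $\iota_j$ to the vertices. We obtain an equivariant chain map $\iota_{j\#}$ of tame norm.

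The simplices in the image of $\iota_{j\#}$ are $R_1$-small in $Q$, for a constant $R_1$ independent of $j$. Indeed, on a subdivided simplex the function $\sigma_j$ differs from its value in the room only at vertices in a door, and only by the switch through that vertex. On the sheet $\sigma=1$, the map $\iota_{j\#}$ at the end of the output neck agrees with $\iota_{(j+1)\#}$ at the end of the input neck.

\subsection*{The cocycle}
For $g\in G$ over $\mathcal T$, define $n(g)\in N$ by $g=n(g)s(\bar g)$. We say that $g$ has \emph{stage $j$} if $\bar g\in\mathcal T$ and $\frac32L^j\leq\hgt g\leq\frac52L^{j+1}$. A \emph{decomposition} of such an element is an expression
$$g=n\,\sigma_j(y)\,\tau\,x,$$
where $n\in N$, $y\in\widetilde Z^\sharp$, the point $x\in B$ is within $10j$ of $\lfloor L^jy\rfloor$, and $\tau\in\Lambda(x,10j)$. The formula $g=n(g)s(\bar g)$ gives the \emph{standard} decomposition, in which $10j$ may be replaced by $5j$.

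\begin{Lem}\label{decomp}
Let $j\geq j_0$, and let $g$ and $g'$ have stage $j$.
\begin{enumerate}
\item[(a)] Suppose two decompositions of $g$ have data $(n,y)$ and $(n',y')$. Then there is $h\in F'$ such that $hy'$ is joined to $y$ by a path of length $O(jL^{-j})$, and $n'\in nK_jh$.
\item[(b)] Let $(n,y)$ be the data of the standard decomposition of $g$, and let $R\leq j/10$. Suppose the $R$-ball about $\bar g$ consists of points of $\Sigma$ of stage $j$, and $d(g,g')\leq R$. Then $g'$ has a decomposition with data $(n',y)$, where $n'\in nM_j$. If instead $g$ and $g'$ lie in $Q$ and are within distance $R$ there, then $g'$ has a decomposition with data $(n,y)$, with no assumption on the ball.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) The projections of $y$ and $y'$ are at distance $O(jL^{-j})$. Since $Z^\sharp$ is a compact polyhedron, they are joined in it by a path of comparable length. Lifting the path gives $h$. The switches of the doors it crosses pass within $j^2$ of $x$, so $\sigma_j(hy')\in\sigma_j(y)\Lambda(x,j^2)$. Hence $n^{-1}n'h^{-1}$ lies in
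$$N\cap\sigma_j(y)\Lambda(x,j^2)\sigma_j(y)^{-1}=\sigma_j(y)\Lambda(x,j^2)'\sigma_j(y)^{-1}.$$
Now $\sigma_j(y)$ is an element of $H_j$ times an ordered product, and $H_j$ centralizes $K_j$. So this group lies in $K_j$.

(b) Write $g^{-1}g'$ as a word of length at most $R$, and move its lamp letters to the left of $\sigma_j(y)$. Each becomes a lamp $g''S$, where $g''=\sigma_j(y)\tau''x''$ lies over $\Sigma$. By (a), $g''\in K_jH_js(\bar g'')$. By Lemma \ref{lamps}, $H_j$ fixes $s(\bar g'')S$. So the lamp lies in $M_j$. In the second situation there are no lamp letters.
\end{proof}

We define an $m$-cochain $\Psi_j$ on $G$. Let $(g_0,\ldots,g_m)$ be $j$-small, let $g_0$ have stage $j$, and choose a decomposition of $g_0$ with data $(n,y)$. The $V$-coordinates of the $g_i$, divided by $L^j$, span an affine simplex in $\mathcal O$. Let $\Delta_y$ be its lift near $y$, and put
$$\Psi_j(g_0,\ldots,g_m)=\Xi_j\Bigl(\int_{\Delta_y}\xi_j\Bigr)(n).$$
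On all other simplices put $\Psi_j=0$. By Lemmas \ref{decomp}(a) and \ref{cside}, the value does not depend on the decomposition. The cochain $\Psi_j$ has finite support.

Let $\Psi$ equal $\Psi_j$ on simplices with $2L^j\leq\hgt g_0<2L^{j+1}$ and $j\geq j_0$, and let it vanish when $\hgt g_0<2L^{j_0}$. Let $\eta$ be the indicator function of the set of $g\in G$ such that, for some $j$, we have $\bar g\in\mathcal T_j$ and $d(\bar g,\overline Z)\leq3j$. Our cocycle is
$$c=\delta\eta\cup\delta\Psi.$$
It has degree $k$, and clearly $\delta c=0$.

Let $\chi_j$ be the indicator function of $\{\hgt\geq2L^j\}$. For $v\in\R N$ put
$$\omega_{j,v}(g_1,\ldots,g_k)=(\chi_j(g_2)-\chi_j(g_1))\,v(n(g_2))\int_{[g_2,\ldots,g_k]}\vartheta.$$
The integral is over the affine simplex spanned by the $V$-coordinates. We use this formula when the simplex is $j$-small and $\bar g_2\in\mathcal T$, and take the value $0$ otherwise. Put $\omega=\omega_{j_0,v_{j_0-1}}$ and $c_0=\delta\eta\cup\omega$.

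\begin{Lem}\label{cocycle}
We have $\|c\|_{p,R}<\infty$ for every $R$, and $\|c-c_0\|_{p,R_1}\leq T_{j_0}^{-4}$.
\end{Lem}
\begin{proof}
Let $(g_0,\ldots,g_k)$ be $R$-small, with $\eta(g_0)\neq\eta(g_1)$ and height in the range of $\Psi_j$ or within $R$ of it, where $j\geq10R+10$. Then the $R$-ball about $\bar g_1$ lies in $\Sigma$. By Lemma \ref{decomp}(b) and the $N_j$-invariance of $\Xi_j$, the value of $\Psi_j$ on every face of $(g_1,\ldots,g_k)$ may be computed with the same data $(n,y)$. Stokes' theorem gives $\delta\Psi_j(g_1,\ldots,g_k)=0$.

Consequently $\delta\Psi(g_1,\ldots,g_k)$ vanishes unless $g_1$ and $g_2$ lie on opposite sides of a level $2L^j$. In that case it equals
$$(\chi_j(g_2)-\chi_j(g_1))\,(\Psi_j-\Psi_{j-1})(g_2,\ldots,g_k),$$
where $\Psi_{j_0-1}=0$. Near that level the standard decomposition uses the sheet $\sigma=1$ of a neck, for both stages. So by Lemma \ref{forms} this value is $\omega_{j,v}(g_1,\ldots,g_k)$. Here $v=\Xi_j(\gin)-v_{j-1}$ if $j>j_0$, and $v=\Xi_{j_0}(\gin)$ if $j=j_0$.

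An element $g_2$ is determined by $\bar g_2$ and $n(g_2)$. Hence $\|\delta\eta\cup\omega_{j,v}\|_{p,R}$ is at most $\|v\|_p$ times a tame factor and a constant depending on $R$. For fixed $R$, the finitely many excluded values of $j$ contribute a finitely supported cochain. For $R=R_1$ no value $j\geq j_0$ is excluded. Both assertions now follow from Lemma \ref{cside}.
\end{proof}

\subsection*{The cycle}
Put $\overline Z_*=\bigcup_{j\geq j_0}\overline Z_j$, and join two of its points if their distance is at most $R_1$. The degree of this graph is bounded by a constant $D$, and $|\overline Z_j|\leq C_0^j$ for a constant $C_0$. Choose $b$, independently of $j_0$, so that $\varrho=2^{-b/p'}$ satisfies $12DC_0\varrho\leq1$.

For $g=\iota_j(y)$ with $y\in\widetilde Z$ and $j\geq j_0$, let the \emph{block} of $\bar g$ be the subgroup of $M$ spanned by the lamps $g\,e_*^iS$, $0\leq i<b$. These lamps lie over $\mathcal T\setminus\Sigma$, so $\mathbf H$ fixes them by Lemma \ref{lamps}. Thus the block depends only on $\bar g$. The $e_*$-coordinate vanishes on $\overline Z$, so different blocks involve different lamps. No block involves a lamp of $M_{j_0}$ or the lamp $\mu_0=S$.

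For a finite set $X\subset\overline Z_*$, let $e_X$ be the average over the sum of its blocks. Then $\|e_X\|_q=\varrho^{|X|}$. A \emph{configuration} declares each point of $\overline Z_*$ open or closed. We identify $e_X$ with the indicator of the event that $X$ is open. In this way linear combinations of the $e_X$ correspond to functions of finitely many points of a configuration, and convolution corresponds to pointwise product. A set is \emph{bad} if, for some $j\geq j_0$, it is connected, meets $\overline Z_j$ and has $j$ points. A configuration is \emph{good} if no bad set is open.

\begin{Lem}\label{peierls}
There is $\theta\in L^q(M)$, supported in the sum of the blocks, such that $\|\theta-1\|_q\leq\frac12$ and $\theta\chi=0$ for every finite combination $\chi$ of the $e_X$ that vanishes on all good configurations.
\end{Lem}
\begin{proof}
Let $\theta_l$ be the product of the factors $1-e_X$ over the first $l$ bad sets. Expand $\theta_l=\sum_Xt_Xe_X$. Only unions of bad sets occur. By M\"obius inversion $|t_X|\leq2^{|X|}$, and $t_X$ is independent of $l$ once $l$ is large.

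Each component of such a union $X$ meets some $\overline Z_j$ and has at least $j$ points. At most $(3D)^i$ connected sets of size $i$ contain a given point. Therefore the sum of $(2\varrho)^{|X|}$ over nonempty unions of bad sets is at most
$$\exp\Bigl(\sum_{j\geq j_0}C_0^j\sum_{i\geq j}(6D\varrho)^i\Bigr)-1\leq\exp(2^{2-j_0})-1\leq\tfrac12.$$
So $\theta_l$ converges in $L^q(M)$ to an element $\theta$ with $\|\theta-1\|_q\leq\frac12$.

Suppose $\chi$ depends only on a finite set $X_0$ and vanishes on good configurations. Once all bad subsets of $X_0$ have been listed, we have $\theta_l\chi=0$. Indeed, closing all points outside $X_0$ turns a configuration with $\theta_l=1$ into a good one.
\end{proof}

With the coefficients of Lemma \ref{zside}, consider for each $j\geq j_0$ the chain
$$y_j=a_{j-1}\nu_{\rm in}+\sum_\rho b_{j,\rho}\,y_\rho-a_j\nu_{\rm out},\qquad\partial y_j=a_{j-1}\gin^\circ-a_j\gout^\circ.$$
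For $i=0,1$ put $y^i=\sum_j\iota_{j\#}(y_j\times\{i\})$, and put $z^1=\sum_j\iota_{j\#}([0,1]\times y_j)$. The terms at the ends of the necks cancel in pairs. We get
$$\partial z^1=y^1-y^0+\text{bottom terms}.$$
By \emph{bottom terms} we mean chains whose vertices have the form $hx$, where $h\in\mathbf H$ and $x$ lies in a fixed finite set $X_*\subset V$ of points of height $L^{j_0}$.

By Lemma \ref{fill}, we can choose once and for all a filling of each unknown, and use the cones on the free ends as their fillings. Capping $y_\rho,\nu_{\rm in},\nu_{\rm out}$ with these gives finitely many cycles, and we choose fillings of those cycles as well. Combine the latter with the same coefficients as in $y_j$, apply $\iota_{j\#}$, and sum over $j$. The fillings of the unknowns cancel by Lemma \ref{zside}(c), and the cones cancel in pairs except for the first. We obtain a $k$-chain $z^0$ on $Q$ with
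$$\partial z^0=y^0+\text{bottom terms}.$$
By Lemma \ref{zside}, the $j$th summands of $z^0$ and $z^1$ have $q$-norm at most a tame multiple of $T_j^{-4}$ when $j>j_0$. Moreover $\|z^0\|_q\leq T_{j_0}^3$.

\begin{Lem}\label{cycle}
There is a $q$-summable $k$-cycle $z$ on $G$, supported on simplices of bounded diameter, such that $\langle c,z\rangle=\langle c,(1-\mu_0)\theta z^0\rangle$.
\end{Lem}
\begin{proof}
Let $\overline Z^0$ and $\overline Z^1$ be the parts of $\overline Z_*$ that come from $Y\times\{0\}$ and $Y\times\{1\}$. Given a configuration, let $W$ consist of $\overline Z^0$ and the points that can be reached from it by a path whose later vertices are all open. For a good configuration, whether a point of $\overline Z_j$ lies in $W$ depends only on the points within graph distance $j$. Also $W$ misses $\overline Z^1$, because a point of $\overline Z^1\cap\overline Z_j$ is at distance at least a constant times $L^j$ from $\overline Z^0$.

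Hence for each simplex $\tau$ over $\overline Z_*$ there is a finite combination $\chi_\tau$ of the $e_X$ which, on good configurations, is the indicator that $\bar\tau$ meets $W$. For simplices over $\overline Z_j$ its $1$-norm is tame. So the chain
$$z'=(1-\mu_0)\,\theta\Bigl(z^0+\sum_\tau z^1(\tau)\,\chi_\tau\,\tau\Bigr)$$
on $G$ is $q$-summable.

We compute $\partial z'$ at a face $\tau'$ of a simplex $\tau$ of $z^1$, using good configurations as Lemma \ref{peierls} allows. If $\bar\tau'$ meets $W$, then $\chi_\tau=1$ for all such $\tau$. If $\bar\tau'$ misses $W$ and some $\chi_\tau=1$, then the vertices of $\bar\tau'$ are adjacent to $W$ without lying in it, so they are closed. Now $\chi_{\tau'}=1$ on the support of $y^0$ and $\chi_{\tau'}=0$ on the support of $y^1$. It follows that $\partial z'$ is a sum of two kinds of terms:
\begin{enumerate}
\item[(i)] bottom terms multiplied by $1-\mu_0$ and by elements of $L^q(M)$;
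\item[(ii)] simplices $\tau'$ over $\overline Z_*$, multiplied by $1-e_{\{\bar g\}}$ for a vertex $g$ of $\tau'$ and by elements of $L^q(M)$.
\end{enumerate}

We remove both kinds by averaging. For $g\in G$ let $M_g$ be spanned by the lamps $gg_1S$, where $g$ acts through $Q$ and $g_1\in Q$ has length at most $t(g)$. If the $B$-coordinate of $g$ lies in $X_*$, take for $t(g)$ a constant larger than $R_1+b$ and than the lengths of all points of $X_*$. For other $g$ over $\overline Z_*$ take $t(g)=R_1+b$. For all remaining $g$ let $M_g$ be trivial.

Let $\mathcal A(g_0,\ldots,g_n)$ be the average of the simplices $(\mu^{(0)}g_0,\ldots,\mu^{(n)}g_n)$, where the $\mu^{(i)}\in M_{g_i}$ are independent and uniformly distributed. Then $\mathcal A$ is an $M$-equivariant chain map. It moves vertices a bounded distance, so it is bounded on $q$-summable chains of bounded diameter. It kills $(1-\mu)(g_0,\ldots,g_n)$ whenever $\mu$ lies in every $M_{g_i}$. This applies to (ii), and it applies to (i) because $\mathbf H$ fixes $\mu_0$ by Lemma \ref{lamps}. Thus $z=\mathcal Az'$ is a cycle.

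Finally, $\mathcal A$ does not change the image of a simplex in $\overline Q$. Consider a simplex of $z'$ that comes from $z^1$ or is changed by $\mathcal A$. Either all its vertices lie over points within $R_1$ of $\overline Z_*$, or all have height below $2L^{j_0}$. In the first case $\delta\eta$ vanishes, and in the second $\Psi$ does. So $c$ vanishes on this simplex and on its average. This proves the formula for $\langle c,z\rangle$.
\end{proof}

\begin{Thm}\label{main}
Let $k\geq3$ and let $A$ be a finitely generated group. There is a finitely generated split extension $G$ of $A$, with solvable kernel of derived length at most nine, such that the natural map
$$\overline H^k_{(p)}(G)\longrightarrow\overline H^k_{(p')}(G)$$
is nonzero whenever $1<p\leq p'<\infty$ and $2\notin[p,p']$.
\end{Thm}
\begin{proof}
Take the group $G$ of Section \ref{group}, which does not depend on $p$ or $p'$. By Lemmas \ref{dual}, \ref{cocycle} and \ref{cycle}, it suffices to show that $\langle c,(1-\mu_0)\theta z^0\rangle\neq0$. The chain $(1-\mu_0)\theta z^0$ is supported on $R_1$-small simplices and has $q$-norm at most $3T_{j_0}^3$. So replacing $c$ by $c_0$ changes the pairing by at most $3/T_{j_0}$.

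Let $\tau$ be a simplex of $Q$ and let $\mu\in M$. By the definition of $v_{j_0-1}$, the value $c_0(\mu\tau)$ is $c_0(\tau)$ if $\mu\in M_{j_0}$, and it is $0$ otherwise. The support of $(1-\mu_0)\theta$ meets $M_{j_0}$ only in the identity. Hence
$$\langle c_0,(1-\mu_0)\theta z^0\rangle=\theta(1)\,\langle c_0,z^0\rangle,\qquad\theta(1)\geq\tfrac12.$$

Consider an $R_1$-small simplex of $Q$ near the level $2L^{j_0}$ with $\eta(g_0)=1$. The function $v_{j_0-1}(n(g))$ is constant on its vertices. This follows from Lemma \ref{decomp} and $K_{j_0}$-invariance, since the standard decompositions there all use the sheet $\sigma=1$. So $\delta\omega$ vanishes on this simplex. Therefore $c_0=\delta(\eta\cup\omega)$ on the simplices of $z^0$, and
$$\langle c_0,z^0\rangle=\langle\eta\cup\omega,\partial z^0\rangle=\langle\omega,y^0\rangle.$$

The only part of $y^0$ near the level $2L^{j_0}$ is $a_{j_0-1}$ times the image $\nu$ of the input neck of $Y\times\{0\}$. It follows that
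$$\langle\omega,y^0\rangle=\langle v_{j_0-1},a_{j_0-1}\rangle\,\langle\delta\chi_{j_0}\cup\vartheta,\nu\rangle,$$
where $\vartheta$ is viewed as a cochain by integration. The last factor equals $\langle\chi_{j_0}\cup\vartheta,\partial\nu\rangle$. This is minus the integral of $\vartheta$ over the upper end of $\nu$, namely $-1$. By Lemma \ref{zside}(b) we conclude that
$$|\langle c,z\rangle|\geq\tfrac14-3/T_{j_0}>0.\qedhere$$
\end{proof}

Since an extension of a solvable group by a solvable group is solvable, we obtain the statement of the abstract.

\begin{Cor}
Let $k\geq3$. Every finitely generated solvable group is a retract of a finitely generated solvable group $G$ with the following property. For $1<p\leq p'<\infty$, the map $\overline H^k_{(p)}(G)\to\overline H^k_{(p')}(G)$ is zero if and only if $p\leq2\leq p'$. In particular $\overline H^k_{(p)}(G)=0$ if and only if $p=2$.
\end{Cor}
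\begin{proof}
If $p\leq2\leq p'$, the map factors through $\overline H^k_{(2)}(G)$, which is zero by \cite{CG}. The converse is the theorem.
\end{proof}

\begin{Rem}
Taking $A$ trivial gives a group of derived length at most nine. It is a permutational wreath product with lamps of order two, and it is an extension of $\Z^d$ by a subgroup $M\rtimes\Lambda$ of bounded derived length. The hypothesis $2\notin[p,p']$ is used only through Lemma \ref{clock}. The product $\|f\|_r\|\phi\|_r$ is exponentially small for $r>2$, whereas for $r=2$ it is at least $P(1)=T^{-1}-T^{-2}$.
\end{Rem}

\end{document}
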